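\documentclass[12pt,reqno]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ve}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\wto}{\rightharpoonup}

\title[ZK below the ground state]{On the asymptotic behavior of solutions to the Zakharov-Kuznetsov equation below the ground state}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that in dimension five, where the Zakharov-Kuznetsov equation is mass supercritical and energy subcritical, every $H^1$ solution below the mass-energy of the ground state either scatters or blows up in finite or infinite time. No symmetry or spatial decay is assumed. The main step holds for all bounded $L^2$ solutions in every dimension $d\ge3$: a localized amount of mass can drift at most a distance $t^{1-\kappa}$ in the transverse directions. In particular, there are no solitary waves or breathers with an oblique velocity.
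\end{abstract}
\maketitle

\section{Introduction and main results}

We study real solutions of the Cauchy problem for the Zakharov-Kuznetsov (ZK) equation
\begin{equation}\label{ZK}
\begin{cases}
\partial_tu+\partial_x(\Delta u+u^2)=0,\qquad t\in\R,\quad z=(x,y)\in\R\times\R^{d-1},\\
u(0,z)=u_0(z).
\end{cases}
\end{equation}
The associated linear group $U(t)=e^{-t\partial_x\Delta}$ has symbol $e^{it\xi(\xi^2+|\eta|^2)}$.

Zakharov and Kuznetsov \cite{ZK} introduced this equation for ion-acoustic waves in a magnetized plasma, the magnetic field being parallel to the $x$-axis. It extends the Korteweg-de Vries (KdV) equation to several dimensions, and it conserves the mass and the energy
\[
M(u)=\int u^2\,dz,\qquad E(u)=\int\Big(\frac12|\nabla u|^2-\frac13u^3\Big)dz.
\]
For $d\le5$ it has the soliton $Q(x-t,y)$, where the ground state $Q$ is the positive radial $H^1$ solution of $-\Delta Q+Q=Q^2$. The scaling critical space is $\dot H^{(d-4)/2}$. Hence $d=5$ is the only dimension in which \eqref{ZK} is mass supercritical and energy subcritical.

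Herr and Kinoshita \cite{HK1} proved local well-posedness in $H^s(\R^d)$ for $d\ge3$ and $s>(d-4)/2$, and global well-posedness in $L^2(\R^3)$. In \cite{HK2} they proved scattering for small data of critical regularity when $d\ge5$. For two-dimensional ZK equations with higher powers, global existence below the ground state is due to Farah, Linares and Pastor \cite{FLP}, who also obtained scattering for small localized data. Blow-up is known for the mass critical two-dimensional cubic equation near the mass of the soliton, see \cite{FHRY,LY}. For \emph{defocusing} equations of KdV type on the line, large data scattering was established in \cite{Do,FLPV,CLS} by means of monotonicity formulas going back to Tao \cite{Ta1}.

The picture is more complete for the focusing cubic Schr\"odinger equation in $\R^3$, which has the same critical regularity as \eqref{ZK} in $\R^5$. Following the method of Kenig and Merle \cite{KM}, it was shown in \cite{HR1,DHR,HR2} that the ground state separates scattering from blow-up. There the passage from radial to general data relies on Galilean invariance, which brings a minimal counterexample to rest. The ZK equation has no such invariance, and to our knowledge the corresponding dichotomy for general data has remained open.

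Our substitute for Galilean invariance comes from the work of Mu\~noz and Ponce \cite{MP} on the Benjamin-Ono equation. They test the equation against a time dependent weight $\Phi$ which increases in $x$. The resulting functional is \emph{linear} in $u$, while its derivative contains the positive term $\int u^2\partial_x\Phi$. This forces local decay around the origin, and the argument was adapted to ZK in \cite{MMPP}. We use the same mechanism to control the motion of a concentrated solution. We construct a solution of the linear equation whose $x$-derivative is almost nonnegative for all times, and we take for $\Phi$ a sum of copies of it placed along the trajectory.

\medskip

We say that $u$ \emph{scatters forward (backward)} if $U(-t)u(t)$ converges in $H^1$ as $t\to+\infty$ ($t\to-\infty$). Our main result is the following.

\begin{thm}\label{TH1}
Let $d=5$, and let $u$ be the maximal solution of \eqref{ZK}, defined on $(T_-,T_+)$, with data $u_0\in H^1(\R^5)$ such that
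\begin{equation}\label{below}
M(u_0)E(u_0)<M(Q)E(Q).
\end{equation}
Then exactly one of the following holds.

(i) $\|u_0\|_2\|\nabla u_0\|_2<\|Q\|_2\|\nabla Q\|_2$. The solution is global, and there are $u_\pm\in H^1$ such that
\[
\lim_{t\to\pm\infty}\|u(t)-U(t)u_\pm\|_{H^1}=0.
\]

(ii) $\|u_0\|_2\|\nabla u_0\|_2>\|Q\|_2\|\nabla Q\|_2$, and
\[
\limsup_{t\uparrow T_+}\|\nabla u(t)\|_2=\limsup_{t\downarrow T_-}\|\nabla u(t)\|_2=\infty.
\]
\end{thm}

The bound on the transverse motion requires neither smallness nor compactness, and it includes the physical dimension $d=3$.

\begin{thm}\label{TH2}
For each $d\ge3$ there is $\kappa>0$ with the following property. Let $u\in (C\cap L^\infty)([0,\infty):L^2(\R^d))$ solve \eqref{ZK} in the sense of distributions. Assume that for some $r,\ve>0$ and some Lipschitz path $z(t)=(x(t),y(t))$,
\begin{equation}\label{conc}
\int_{|z-z(t)|\le r}u^2(t,z)\,dz\ge\ve\qquad\text{for all }t\ge0.
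\end{equation}
Then
\[
|y(t)|=O(t^{1-\kappa})\qquad\text{as }t\uparrow\infty.
\]
\end{thm}

\begin{rem}
The threshold \eqref{below} is sharp, since the soliton neither scatters nor blows up. The data $sQ$ fall under (i) for $0<s<1$ and under (ii) for $s>1$. Every nonzero datum with $E(u_0)\le0$ falls under (ii). We do not decide whether $T_\pm$ are finite in case (ii).
\end{rem}

\begin{rem}
By Theorem \ref{TH2}, a nonzero $L^2$ solution satisfying $u(t+T,z)=u(t,z-z_0)$ for some $T>0$ must have $z_0$ on the $x$-axis. The underlying reason is that a positive source moving obliquely radiates long waves. For steady waves, a related obstruction at zero frequency was used by Gravejat \cite{Gr} for the Gross-Pitaevskii equation.
\end{rem}

\begin{rem}
Several other ideas in the proof are borrowed. The reduction to a minimal compact solution follows \cite{KM,DHR,HR2}, although we carry it out with weak limits, in the spirit of \cite{Me}. Virial identities in the transverse variables alone appear in \cite{TF,Sa} for KP equations and in \cite{Ma} for Schr\"odinger equations. The double Duhamel argument comes from \cite{CKSTT,Ta2,KV}, and the anisotropic Strichartz norm from \cite{HK2}.
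\end{rem}

In Section 2 we construct the weight and collect the linear, local and variational estimates. Theorem \ref{TH2} is proved in Section 3, and Theorem \ref{TH1} in Section 4.

\section{Preliminary estimates}

We write $\la y\ra=(1+|y|^2)^{1/2}$, and $(\cdot,\cdot)$ is the $L^2$ inner product. The letters $L,R$ in sums run over $\{1,2,4,\dots\}$. The weight is built from the following functions.

\begin{lem}\label{weight}
Let $d\ge3$. There are $\gamma,C>0$ and, for each $N\ge1$, a real Schwartz function $\varphi_N$ such that for all $(t,x,y)$
\begin{gather}
\partial_xU(t)\varphi_N(x,y)\ge(2+|x|+2|t|)^{-\gamma}\la y\ra^{-7/6}-CN^{-\gamma}\la y\ra^{-9/8},\label{w1}\\
\|\varphi_N\|_1\,\|U(t)\varphi_N\|_\infty\le CN^{d+4}\la t\ra^{-1}.\label{w2}
\end{gather}
\end{lem}

\begin{proof}
Let $n=d-1\ge2$. Fix real Schwartz functions $G$ on $\R$ and $\chi\ge0$ on $\R^n$, with $\widehat G$ supported in $1\le|\xi|\le2$ and $\widehat\chi$ supported in $|\eta|\le1$. Put $g=G'$, and normalize so that $g(0)=\chi(0)=1$. Then
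\[
\Psi_{L,R}:=U(t)\Big[g\Big(\frac xL\Big)\chi\Big(\frac yR\Big)\Big]=\frac1{(2\pi)^d}\iint e^{i(X\xi+Y\cdot\eta+\sigma\xi|\eta|^2+\tau\xi^3)}\widehat g(\xi)\widehat\chi(\eta)\,d\xi\, d\eta,
\]
where $X=x/L$, $Y=y/R$, $\sigma=t/(LR^2)$ and $\tau=t/L^3$. Setting $\omega=|X|+|\sigma|+|\tau|$, we claim that
\begin{equation}\label{block}
|\Psi_{L,R}|\lesssim\la Y\ra^{-4/3},\qquad|\Psi_{L,R}|\lesssim\la\omega\ra^{-1/3},\qquad|\Psi_{L,R}-\chi(Y)|\lesssim\omega.
\end{equation}
The third bound is immediate. For $t\neq0$, the formula for the Schr\"odinger kernel gives
\[
\Psi_{L,R}=\int\chi(Y')\int c_\pm|\sigma\xi|^{-n/2}e^{i(X\xi+\tau\xi^3-|Y-Y'|^2/(4\sigma\xi))}\,\widehat g(\xi)\,d\xi\,dY',
\]
where $c_\pm$ depends on the sign of $\sigma\xi$. The third derivative of the phase is $6\tau+\frac32|Y-Y'|^2\sigma^{-1}\xi^{-4}$, and these two terms have the same sign. By van der Corput's lemma,
\begin{equation}\label{block2}
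|\Psi_{L,R}|\lesssim|\sigma|^{-n/2}\min\big(1,|\sigma|^{1/3}\la Y\ra^{-2/3}\big).
\end{equation}
This gives the first bound when $1\le|Y|\le8|\sigma|$. When $|Y|\ge\max(1,8|\sigma|)$, we integrate by parts twice in $\eta$. The second bound follows from \eqref{block2} if $|\sigma|\ge\omega/4$. Otherwise $|X+\sigma|\eta|^2|+|\tau|\ge\omega/2$ on the support of $\widehat\chi$. We then use van der Corput's lemma in $\xi$ if $|\tau|\ge\omega/100$, and one integration by parts in $\xi$ if not. This proves \eqref{block}.

Let $\theta=1/50$. Geometric means of the bounds \eqref{block} yield
\[
|\Psi_{L,R}|\lesssim\la Y\ra^{-5/4}\la\omega\ra^{-\theta},\qquad|\Psi_{L,R}-\chi(Y)|\lesssim\la Y\ra^{-5/4}\omega^\theta.
\]
Define
\[
\rho=1+|x|+|t|^{1/3}+|t|\la y\ra^{-2},\qquad q=\max\big(R/\la y\ra,\la y\ra/R\big).
\]
Then $\omega\lesssim q^2\rho/L$ if $L\ge\rho$, and $\la\omega\ra\gtrsim q^{-2}\rho/L$ if $L<\rho$. Since $2\theta<\frac54-\frac76$ and $\chi\ge0$,
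\[
\sum_RR^{-7/6}\la y/R\ra^{-5/4}q^{2\theta}\lesssim\la y\ra^{-7/6}\lesssim\sum_RR^{-7/6}\chi(y/R).
\]
Hence there are $c_0,C_0>0$ such that
\[
\la y\ra^{7/6}\sum_RR^{-7/6}\Psi_{L,R}\ge
\begin{cases}
c_0-C_0(\rho/L)^\theta,&L\ge\rho,\\
-C_0(L/\rho)^\theta,&L<\rho.
\end{cases}
\]
For $0<\gamma\le\theta/2$, we multiply by $L^{-\gamma}$ and sum, to obtain
\begin{equation}\label{positive}
\sum_{L,R}L^{-\gamma}R^{-7/6}\Psi_{L,R}\ge\Big(\frac{c_0}{2^\gamma-1}-C_1\Big)\rho^{-\gamma}\la y\ra^{-7/6},
\end{equation}
with $C_1$ independent of $\gamma$. We fix $\gamma$ so small that the factor in parentheses is at least $1$, and set
\[
\varphi_N(x,y)=\sum_{L,R\le N}L^{1-\gamma}R^{-7/6}\,G(x/L)\,\chi(y/R).
\]
Thus $\partial_xU(t)\varphi_N$ is the part $L,R\le N$ of the sum in \eqref{positive}. By \eqref{block}, the omitted terms are bounded by a constant times
\[
N^{-\gamma}\sum_RR^{\gamma-7/6}\la y/R\ra^{-4/3}\lesssim N^{-\gamma}\la y\ra^{-9/8}.
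\]
Since $\rho\le2+|x|+2|t|$, this proves \eqref{w1}. Finally, $\|\varphi_N\|_1\lesssim N^{d+1}$, and \eqref{block2} with $G$ in place of $g$ gives $\|U(t)\varphi_N\|_\infty\lesssim\la t\ra^{-1}\sum_{L,R\le N}L^2R^{5/6}\lesssim N^3\la t\ra^{-1}$.
\end{proof}

For the remainder of this section, $d=5$. We let $D=|\partial_x|$, and we denote by $P_\nu$ the Fourier projection onto $|\xi|\le\nu$. For a time interval $I$, set
\[
Z_I(w)=\|D^{1/2}w\|_{L^2_IL^4_yL^2_x},\qquad Z_I^*(F)=\|D^{1/2}F\|_{L^2_IL^{4/3}_yL^2_x},
\]
so that
\begin{equation}\label{dual}
\Big|\int_I(\partial_xF,w)\,dt\Big|\le Z_I^*(F)\,Z_I(w).
\end{equation}
Estimates of the following kind appear in \cite{LS,RV,HK2}.

\begin{lem}\label{linear}
One has
\begin{gather}
\|\partial_x^2P_\nu U(t)f\|_\infty\lesssim\min\big(\nu|t|^{-2},|t|^{-7/3}\big)\|f\|_1,\label{disp}\\
\|\partial_xU(t)f\|_{L^\infty_xL^2_{t,y}}\lesssim\|f\|_2.\label{kato}
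\end{gather}
If $\partial_tw+\partial_x\Delta w=F_1+\partial_xF_2+\partial_xP_\nu F_3$ on $I$, and $t_0,t\in I$, then
\begin{equation}\label{str}
Z_I(w)\lesssim\|w(t_0)\|_2+\mathcal N,\qquad\|U(-t)w(t)-U(-t_0)w(t_0)\|_2\lesssim\mathcal N,
\end{equation}
where $\mathcal N=\|F_1\|_{L^1_IL^2}+Z_I^*(F_2)+C_\nu\|F_3\|_{L^{18/11}_IL^{3/2}}$.
\end{lem}

\begin{proof}
The kernel in \eqref{disp} is $ct^{-2}\int_{-\nu}^\nu e^{i(x\xi+t\xi^3-|y|^2/(4t\xi))}d\xi$. On each side of $\xi=0$, the third derivative of the phase has modulus at least $6|t|$, so van der Corput's lemma gives \eqref{disp}. For \eqref{kato}, change variables from $\xi$ to $\xi(\xi^2+|\eta|^2)$ and use Plancherel's theorem in $(t,y)$.

For fixed $\xi$, the linear equation is the Schr\"odinger equation in $\R^4$ with time variable $\xi t$. We apply the endpoint Strichartz estimate of \cite{KT}, for the pair $(2,4)$, and take the $L^2_\xi$ norm. Minkowski's inequality then gives \eqref{str} when $F_3=0$. Next, \eqref{disp} and interpolation give $\|\partial_x^2P_\nu U(t)\|_{L^{3/2}\to L^3}\le C_\nu|t|^{-7/9}$. By the Hardy-Littlewood-Sobolev inequality,
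\[
\Big\|\int_IU(-s)\partial_xP_\nu F_3(s)\,ds\Big\|_2\le C_\nu\|F_3\|_{L^{18/11}_IL^{3/2}}.
\]
Since $18/11<2$, the retarded estimate follows from the Christ-Kiselev lemma \cite{CK}.
\end{proof}

By \eqref{disp} and density, $\|U(t)f\|_3\to0$ as $|t|\to\infty$ for $f\in H^1$, and for $f\in L^2$
\begin{equation}\label{weak0}
(U(t)f)(\cdot+z)\wto0\qquad\text{as }|t|+|z|\to\infty.
\end{equation}

The local theory of \cite{HK1} gives, for $\|u_0\|_{H^1}\le A$, a unique solution in a Bourgain space $X^{1,b}$, $b>1/2$. Its time of existence and its norm are controlled by $A$, and it depends smoothly on $u_0$. We use the usual consequences. Solutions are limits in $C_tH^1$ of smooth solutions, they conserve $M$ and $E$, and they continue as long as their $H^1$ norm stays bounded. Moreover, \eqref{kato} and \eqref{str} transfer to $X^{1,b}$. Thus, if $|I|\le1$ and $\|u\|_{L^\infty_IH^1}\le A$, then
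\begin{equation}\label{local}
Z_I(u)+Z_I(\nabla u)+\|\partial_x\nabla u\|_{L^\infty_xL^2(I\times\R^4)}\le C(A).
\end{equation}

\begin{lem}\label{wc}
Let $u_k$ be solutions on a compact interval $I\ni0$, bounded in $L^\infty_IH^1$, with $u_k(0)\wto f$. Then the solution $V$ with data $f$ exists on $I$, and $u_k(t_k)\wto V(t)$ in $H^1$ whenever $t_k\to t$. If $u_k(0)\to f$ in $L^2$, then $u_k(t_k)\to V(t)$ in $L^2$.
\end{lem}

\begin{proof}
On a short interval, $u_k$ is bounded in $X^{1,b}$ and $\partial_tu_k$ is bounded in $L^\infty_tH^{-2}$. Every subsequence therefore has a further subsequence which converges weakly in $X^{1,b}$ and strongly in $C_tL^2_{loc}$. The limit solves \eqref{ZK} with data $f$, so it is $V$. Finitely many such steps cover $I$. The last assertion follows from the conservation of mass.
\end{proof}

\begin{lem}\label{quiet}
For each $A>0$ there is $\ve_0>0$ such that the following holds for every solution with $\|u\|_{L^\infty_IH^1}\le A$.

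(a) If $\|u\|_{L^\infty_IL^3}\le\ve_0$, then $Z_I(u)\le C(A)$.

(b) If $I=[0,\infty)$ and $Z_I(u)<\infty$, then $u$ scatters forward.
\end{lem}

\begin{proof}
For a function $f$ of $x$ alone, $\|\widehat f\|_1\lesssim\|f\|_2^{1/2}\|f'\|_2^{1/2}$. Using $|\xi_1+\xi_2|^{1/2}\le|\xi_1|^{1/2}+|\xi_2|^{1/2}$, Young's inequality in $\xi$ and H\"older's inequality in $(t,y)$, we get
\begin{gather}
Z_I^*(u^2)\lesssim A\,Z_I(u),\label{p1}\\
Z_I^*(hw)\lesssim\|h\|_{L^\infty_IL^2}^{1/2}\|\partial_xh\|_{L^\infty_IL^2}^{1/2}Z_I(w)+Z_I(h)^{1/2}Z_I(\partial_xh)^{1/2}\|w\|_{L^\infty_IL^2}.\label{p2}
\end{gather}

(a) For $0<\delta<1$, let $v=(P_{\delta^{-3}}-P_\delta)u$. Consider a pair of $x$-frequencies $|\xi_1|\le|\xi_2|$ contributing to $u^2-v^2$. Either $|\xi_1|\le\delta$, or else $|\xi_1|>\delta$ and $|\xi_2|>\delta^{-3}$. In the second case $|\xi_2|^{1/2}\le\delta^{3/4}|\xi_1|^{-1/4}|\xi_2|$. Also,
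\[
\int_{|\xi|\le\delta}|\widehat f|\,d\xi\lesssim\delta^{1/2}\|f\|_2,\qquad\int_{|\xi|>\delta}|\xi|^{-1/4}|\widehat f|\,d\xi\lesssim\delta^{-1/4}\|D^{1/2}f\|_2.
\]
It follows that $\|D^{1/2}(u^2-v^2)\|_{L^2_x}\lesssim\delta^{1/2}\|u\|_{H^1_x}\|D^{1/2}u\|_{L^2_x}$, and so $Z_I^*(u^2-v^2)\lesssim\delta^{1/2}AZ_I(u)$.

By the Bernstein and H\"older inequalities, $\|v\|_{L^3_IL^3}^3\le C_\delta AZ_I(u)^2$. By the M.~Riesz theorem, $\|v\|_{L^\infty_IL^3}\lesssim\ve_0$. Hence
\[
\|v^2\|_{L^{18/11}_IL^{3/2}}\le\|v\|_{L^\infty_IL^3}^{1/6}\|v\|_{L^3_IL^3}^{11/6}\le C_{\delta,A}\,\ve_0^{1/6}Z_I(u)^{11/9}.
\]
Now \eqref{str}, with $\nu=2\delta^{-3}$, gives
\[
Z_I(u)\le CA+C\delta^{1/2}AZ_I(u)+C_{\delta,A}\,\ve_0^{1/6}Z_I(u)^{11/9}.
\]
The same holds on compact subintervals, where $Z$ is finite by \eqref{local}. We choose first $\delta$ and then $\ve_0$ small, and conclude by continuity in the interval.

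(b) By \eqref{p1} and \eqref{str}, $U(-t)u(t)$ converges in $L^2$ to some $u_+\in H^1$. Given $0<\delta<1$, take a real $\psi$ with $\widehat\psi\in C_c^\infty(\{\xi\ne0\})$ and $\|u_+-\psi\|_{H^1}\le\delta$. Write $u=v+h$ with $v=U(t)\psi$. There is an integer $T\ge1$ such that $\|h(t)\|_2\le2\delta$ and $\|h(t)\|_{H^1}\le2A+1$ for $t\ge T$. The function $w=\nabla u$ solves
\[
\partial_tw+\partial_x\Delta w=-2\partial_x(vw)-2\partial_x(hw).
\]
By \eqref{disp} and nonstationary phase, $|v|+|\partial_xv|\le C_\psi t^{-2}\la x/t\ra^{-2}$ for $t\ge1$. Therefore \eqref{local} gives
\[
\|\partial_x(vw)\|_{L^2([k,k+1]\times\R^5)}\le C_{\psi,A}\,k^{-3/2},
\]
so $\partial_x(vw)\in L^1([T,\infty):L^2)$. By \eqref{str} and \eqref{p2}, the finite quantity $S=Z_{[T,T']}(w)$ satisfies
\[
S\le C(A)\,\delta^{1/2}S+C_{\psi,u}(1+S)^{1/2},
\]
uniformly in $T'$. For small $\delta$ this shows that $Z_{[T,\infty)}(w)<\infty$, and hence that $Z^*_{[T,\infty)}(hw)<\infty$. By \eqref{str}, $U(-t)w(t)$ converges in $L^2$.
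\end{proof}

We turn to the variational estimates. The Pohozaev identities give $\|\nabla Q\|_2^2=5M(Q)$, $\int Q^3=6M(Q)$ and $E(Q)=M(Q)/2$. For $f\in H^1(\R^5)$, define
\begin{gather*}
\mu(f)=\frac{M(f)E(f)}{M(Q)E(Q)},\qquad\zeta(f)=\frac{\|f\|_2^{1/2}\|\partial_xf\|_2^{1/2}}{\|Q\|_2},\\
W(f)=2\|\nabla_yf\|_2^2-\frac43\int f^3=4E(f)-2\|\partial_xf\|_2^2.
\end{gather*}
Thus
\begin{equation}\label{MW}
M(f)W(f)=2M(Q)^2\big(\mu(f)-\zeta(f)^4\big).
\end{equation}

\begin{lem}\label{var}
(a) For every $f\in H^1$,
\begin{equation}\label{GN}
\|f\|_3^3\le\tfrac32\,\zeta(f)\,\|\nabla_yf\|_2^2.
\end{equation}
In particular, $\zeta(f)>1$ if $W(f)<0$ or $E(f)<0$.

(b) If $\mu(f)<1$, then $\zeta(f)-1$ and $\|f\|_2\|\nabla f\|_2-\|Q\|_2\|\nabla Q\|_2$ are nonzero and have the same sign. If in addition $\zeta(f)<1$, then $\zeta(f)^4\le\mu(f)$.

(c) Let $0\le\mu_0<1$ and $\mathcal B=\{f\in H^1:\mu(f)\le\mu_0,\ \zeta(f)>1\}$. Every bounded sequence in $\mathcal B$ has a subsequence which, after translations, converges weakly to an element of $\mathcal B$.
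\end{lem}

\begin{proof}
Let $f\neq0$. By \cite{We}, the function $Q$ optimizes the Gagliardo-Nirenberg inequality, so
\[
\|f\|_3^3\le6\cdot5^{-5/4}\|Q\|_2^{-1}\|f\|_2^{1/2}\|\nabla f\|_2^{5/2}.
\]
Applying this to $f(x,sy)$, with $s=2\|\partial_xf\|_2/\|\nabla_yf\|_2$, gives (a).

Put $\beta=\|f\|_2^2\|\nabla f\|_2^2/M(Q)^2$, which equals $5$ at $Q$. By \eqref{GN}, $\mu\ge\zeta^4+(1-\zeta)(\beta-\zeta^4)$, where $\beta\ge\zeta^4$. This proves the last claim in (b). It also gives
\[
0<1-\mu\le(1-\zeta)(1+\zeta+\zeta^2+\zeta^3+\zeta^4-\beta),
\]
which proves the first.

For (c) we use the profile decomposition of \cite{HmK}. Along a subsequence of the given $f_k$, there are weak limits $f^j$ of translates of $f_k$ such that $\sum_j\int(f^j)^3=\lim\int f_k^3$ and $\sum_j\|\partial^\alpha f^j\|_2^2\le\lim\|\partial^\alpha f_k\|_2^2$ for $|\alpha|\le1$. If some $f^j$ has negative energy, it belongs to $\mathcal B$. Otherwise $0\le E(f^j)\le\lim E(f_k)$, so $\mu(f^j)\le\mu_0$ for every $j$. By \eqref{MW}, $\sum_jW(f^j)\le\lim W(f_k)<0$. Hence $\zeta(f^j)>1$ for some $j$.
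\end{proof}

\section{Proof of Theorem \ref{TH2}}

In this section the constants may depend on $d,r,\ve$, on $\sup_t\|u(t)\|_2$, and on the Lipschitz constant of the path.

Let $T\ge2$, and let $m$ be the integer part of $|y(T)-y(0)|$, so that $m\lesssim T$. We may assume that $m\ge1$. Let $e$ be the unit vector in the direction of $y(T)-y(0)$. For $1\le j\le m$, choose $t_j\in[0,T]$ with
\[
e\cdot(y(t_j)-y(0))=j.
\]
Then $|t_j-t_k|\gtrsim|j-k|$. With $\varphi_N$ from Lemma \ref{weight}, define the weight
\[
\Phi(t,z)=\sum_{j=1}^m\big(U(t-t_j)\varphi_N\big)(z-z(t_j)).
\]
We test \eqref{ZK} against $\Phi$. Since $\partial_t\Phi+\partial_x\Delta\Phi=0$, all the linear terms cancel:
\begin{equation}\label{vir1}
\frac d{dt}\int u\,\Phi\,dz=\int u^2\,\partial_x\Phi\,dz.
\end{equation}

We first bound the right-hand side from below. For $t_j\le t\le t_j+1$ and $|z-z(t)|\le r$, the positive term in \eqref{w1} for the $j$-th summand is at least some $c>0$. The negative terms add up to $O(N^{-\gamma})$, because
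\[
\sum_{j=1}^m\la y-y(t_j)\ra^{-9/8}\le\sum_{j\in\Z}\la e\cdot(y-y(0))-j\ra^{-9/8}\lesssim1.
\]
Using $u^2\ge0$ and \eqref{conc}, we find that
\begin{equation}\label{low}
\int_0^{T+1}\!\!\int u^2\,\partial_x\Phi\,dz\,dt\ge cm-CN^{-\gamma}T.
\end{equation}

On the other hand, \eqref{w2} shows that for every $t$
\begin{equation}\label{up}
\|\Phi(t)\|_2^2\lesssim N^{d+4}\sum_{j,k=1}^m\la t_j-t_k\ra^{-1}\lesssim N^{d+4}\,T\log T.
\end{equation}
Combining \eqref{vir1}, \eqref{low} and \eqref{up}, we arrive at
\[
m\lesssim N^{-\gamma}T+N^{(d+4)/2}(T\log T)^{1/2}.
\]
For $N=T^{1/(2d+8)}$ the last term is $T^{3/4}(\log T)^{1/2}$. The theorem follows with $\kappa=\gamma/(2d+8)$. \qed

\section{Proof of Theorem \ref{TH1}}

From now on $d=5$. We call a solution \emph{compact} if it is nonzero, global and bounded in $H^1$, and if every sequence $u(t_k)$ has a subsequence which converges in $L^2$ after translations. We first prove a rigidity statement. We then show that a failure of either (i) or (ii) would contradict it.

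\begin{lem}\label{lowfreq}
If $u$ is a compact solution, then for $0<\nu\le1$
\[
\sup_{t\in\R}\|P_\nu u(t)\|_{H^1}^2\lesssim\nu\log(2/\nu).
\]
\end{lem}

\begin{proof}
The constant will depend only on $\sup_t\|u(t)\|_{H^1}$, so we may take $t=0$. Let $(w,F)$ be either $(u,u^2)$ or $(\partial_{y_j}u,2u\,\partial_{y_j}u)$. It suffices to bound $f=P_\nu w(0)$ in $L^2$. Sobolev's inequality in $\R^4$ gives
\begin{equation}\label{sob}
\|u\|_{L^4_yL^2_x}\le\|u\|_{L^2_xL^4_y}\lesssim\|\nabla_yu\|_2.
\end{equation}
Hence $F(t)$ is bounded in $L^1\cap L^{4/3}_yL^1_x$.

By compactness and \eqref{weak0}, $U(-t)w(t)\wto0$ as $t\to\pm\infty$. Duhamel's formula then gives $f=a_++b_+=a_-+b_-$, where
\[
a_\pm=\int_0^{\pm1}U(-t)\partial_xP_\nu F(t)\,dt,\qquad b_\pm=\int_{\pm1}^{\pm\infty}U(-t)\partial_xP_\nu F(t)\,dt,
\]
and the improper integrals converge weakly. By \eqref{str} and Bernstein's inequality, $\|a_\pm\|_2\lesssim\nu$. By \eqref{disp},
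\[
|(b_+,b_-)|\lesssim\int_1^\infty\!\!\int_1^\infty\min\big(\nu(t+s)^{-2},(t+s)^{-7/3}\big)\,ds\,dt\lesssim\nu\log(2/\nu).
\]
The lemma follows from the identity $\|f\|_2^2=(f,a_++a_-)-(a_+,a_-)+(b_+,b_-)$.
\end{proof}

\begin{lem}\label{rigid}
No compact solution satisfies $\sup_t\zeta(u(t))<1$, and no compact solution satisfies $\sup_tW(u(t))<0$.
\end{lem}

\begin{proof}
Let $u$ be compact. There is $r>0$ such that, for each $j\in\Z$, some ball $B(z(j),r)$ carries three quarters of the mass of $u(j)$. The functions $u(j,\cdot+z(j))$ then form a precompact set in $L^2$. By Lemma \ref{wc}, so do the functions $u(j+s,\cdot+z(j))$ with $0\le s\le1$. Hence $|z(j+1)-z(j)|$ is bounded. By linear interpolation we get a Lipschitz path $z(t)=(x(t),y(t))$ such that
\begin{equation}\label{precomp}
\{u(t,\cdot+z(t)):t\in\R\}\ \text{ is precompact in }L^2,\text{ and hence in }L^3.
\end{equation}
In particular $\inf_t\|u(t)\|_3>0$, and Theorem \ref{TH2} applies. For large $T$, set
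\[
R=T^{1-\kappa/2},\qquad\nu=T^{-2},\qquad\text{so that}\qquad\sup_{0\le t\le T}|y(t)|=o(R).
\]
Below, $o(1)$ refers to $T\to\infty$, uniformly in $t\in[0,T]$.

Let $a(y)=y\la y/R\ra^{-1}$. Then $|a|\le R$, and the symmetric matrix $\nabla a$ satisfies
\begin{equation}\label{hess}
\la y/R\ra^{-3}\,\mathrm{Id}\le\nabla a\le\mathrm{Id}.
\end{equation}
The operators $\Gamma=a\cdot\nabla_y+\frac12\dv a$ and $B=\partial_x^{-1}(1-P_\nu)$ are antisymmetric and commute. Define
\[
J(t)=(Bu(t),\Gamma u(t)).
\]
Then $J'=-2((1-P_\nu)(\Delta u+u^2),\Gamma u)$. Writing $v=(1-P_\nu)u$ and integrating by parts, we obtain
\begin{equation}\label{vir2}
\begin{aligned}
J'(t)={}&\underbrace{2\int(\nabla a)\nabla_yv\cdot\nabla_yv}_{=:A_1(t)}-\underbrace{\frac12\int v^2\,\Delta_y\dv a}_{=:A_2(t)}\\
&-\underbrace{\frac13\int u^3\dv a}_{=:A_3(t)}+\underbrace{2(u^2,\Gamma P_\nu u)}_{=:A_4(t)}.
\end{aligned}
\end{equation}
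By \eqref{sob} and Bernstein's inequality,
\[
|A_4|\le2\|u\|_{L^4_yL^2_x}^2\|\Gamma P_\nu u\|_{L^2_yL^\infty_x}\lesssim R\nu^{1/2}=o(1).
\]
This estimate also shows that $A_4$, like the other terms, is continuous on $H^1$. Thus \eqref{vir2} is justified by approximation with smooth solutions.

Next, $A_2=O(R^{-2})$. The function $\dv a$ is bounded and equals $4+O(|y|^2/R^2)$. Since $|y(t)|=o(R)$, \eqref{precomp} gives $A_3=\frac43\int u^3+o(1)$. By Lemma \ref{lowfreq}, we may replace $v$ by $u$ in $A_1$ with an error $o(1)$. Therefore
\begin{equation}\label{vir3}
J'(t)=2\int(\nabla a)\nabla_yu\cdot\nabla_yu-\frac43\int u^3+o(1).
\end{equation}

To bound $J$, we split the $x$-frequencies into $|\xi|>1$ and the shells $2^{-j-1}<|\xi|\le2^{-j}$, $j\ge0$. These projections commute with $B$ and $\Gamma$, so Lemma \ref{lowfreq} yields
\begin{equation}\label{Jbound}
|J(t)|\lesssim R\Big(1+\sum_{1\le2^j\le1/\nu}2^j\|P_{2^{-j}}u(t)\|_{H^1}^2\Big)\lesssim R\log^2T=o(T).
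\end{equation}

If $\sup_tW(u(t))<0$, then \eqref{hess} and \eqref{vir3} give $J'\le-c<0$ on $[0,T]$, with $c$ independent of $T$. This contradicts \eqref{Jbound}.

If $\zeta(u(t))\le\zeta_0<1$ for all $t$, we apply \eqref{GN} to $f=\la y/R\ra^{-3/2}u(t)$. We have $\zeta(f)\le\zeta_0$, and $\|f\|_3=\|u(t)\|_3+o(1)$ by \eqref{precomp}. Thus
\[
J'(t)\ge2\|\nabla_yf\|_2^2-\frac43\|u(t)\|_3^3+o(1)\ge\frac43\Big(\frac1{\zeta_0}-1\Big)\|u(t)\|_3^3+o(1)\ge c>0,
\]
which again contradicts \eqref{Jbound}.
\end{proof}

Now let $u_0\neq0$ satisfy \eqref{below}, that is, $\mu(u_0)<1$. By Lemma \ref{var}(b), the conservation laws and continuity, one of the two strict inequalities in Theorem \ref{TH1} holds, and it persists on $(T_-,T_+)$. In case (i) the solution is therefore global and bounded in $H^1$, with $\zeta(u(t))\le\mu(u_0)^{1/4}<1$. In case (ii) we have $\zeta(u(t))>1$ for all $t$. By the symmetry $u(t,x,y)\mapsto u(-t,-x,y)$, it suffices to treat positive times.

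\subsection*{Case (ii)}
Suppose that $\|u(t)\|_{H^1}\le A$ on $[0,T_+)$, so that $T_+=\infty$. Define $\mathcal B$ with $\mu_0=\max(\mu(u_0),0)$. Let $\mathcal S$ be the set of global solutions with values in $\mathcal B$ and with $H^1$ norm at most $A$ at all times. Note that a solution which meets $\mathcal B$ stays in $\mathcal B$.

Lemmas \ref{var}(c) and \ref{wc}, applied to $u(k)$ as $k\to\infty$, show that $\mathcal S$ is not empty. Applied to a minimizing sequence, they show that $\mathcal S$ has an element $V$ of least mass. Applied to any sequence $V(t_k)$, they give a subsequence of translates converging weakly to the data of an element of $\mathcal S$. By minimality no mass is lost, so the convergence is strong in $L^2$. Thus $V$ is compact. By \eqref{MW} we have $\sup_tW(V(t))<0$, which contradicts Lemma \ref{rigid}.

\subsection*{Case (i)}
Fix $A>0$ and $0<\zeta_0<1$. Let $\mathcal G$ be the set of global solutions with $\|u(t)\|_{H^1}\le A$ and $\zeta(u(t))\le\zeta_0$ for all $t$. It is invariant under translations and time reversal, and it is closed under the weak limits of Lemma \ref{wc}. We must show that all its elements scatter forward.

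Call $t$ an \emph{active time} of $u\in\mathcal G$ if $\|u(t)\|_3\ge\ve_0$, with $\ve_0$ from Lemma \ref{quiet}. By that lemma and \eqref{local}, $u$ scatters forward if and only if its active times are bounded above. Summing the Gagliardo-Nirenberg inequality over unit cubes, we find $\ve_1=\ve_1(A)>0$ such that at each active time there is a point $z$ with
\begin{equation}\label{bubble}
\|u(t,\cdot+z)\|_{L^2([0,1]^5)}\ge\ve_1.
\end{equation}
This inequality passes to weak $H^1$ limits.

\begin{lem}\label{incoming}
Let $u_k\in\mathcal G$, $t_k\ge0$ and $z_k\in\R^5$, with $\sup_kZ_{[0,t_k]}(u_k)<\infty$. Assume that
\[
u_k(t_k,\cdot+z_k)\wto V(0),\qquad(U(t_k)u_k(0))(\cdot+z_k)\wto\phi,
\]
where $V\in\mathcal G$. Then $M(\phi)=M(V)$.
\end{lem}

\begin{proof}
Let $v_k(t)=u_k(t+t_k,\cdot+z_k)$, so that $U(t_k)v_k(-t_k)\wto\phi$. If $t_k\to\tau<\infty$ along a subsequence, then $\phi=U(\tau)V(-\tau)$ by Lemma \ref{wc}, and we are done.

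If $t_k\to\infty$, then $Z_{(-\infty,0]}(V)<\infty$ by weak lower semicontinuity. By Lemma \ref{quiet}(b), $U(T)V(-T)$ converges in $H^1$ to some $V_-$ as $T\to\infty$. For $\psi\in L^2$ and $t_k\ge T$, \eqref{dual} and \eqref{p1} give
\[
\big|\big(U(T)v_k(-T)-U(t_k)v_k(-t_k),\psi\big)\big|\le C\,Z_{(-\infty,-T]}(U(\cdot)\psi),
\]
with $C$ independent of $k$ and $T$. Letting $k\to\infty$ and then $T\to\infty$, we find that $\phi=V_-$.
\end{proof}

\begin{lem}\label{select}
Let $u_k\in\mathcal G$ be solutions which do not scatter forward. Along a subsequence, there are $t_k\ge0$ and $z_k$ such that $\sup_kZ_{[0,t_k]}(u_k)<\infty$ and $u_k(t_k,\cdot+z_k)\wto V(0)$, where $V\in\mathcal G$ does not scatter forward.
\end{lem}

\begin{proof}
Let $t_k^1$ be the first active time of $u_k$ in $[0,\infty)$, and let $t_k^{j+1}$ be the first one in $[t_k^j+1,\infty)$. Let $z_k^j$ be corresponding points in \eqref{bubble}. By Lemma \ref{quiet}(a) and \eqref{local}, $Z_{[0,t_k^j]}(u_k)\le C(A,j)$. After a diagonal extraction, the limits $V^j$ and $\phi^j$ of Lemma \ref{incoming} exist for every $j$, and
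\begin{equation}\label{masses}
M(\phi^j)=M(V^j)\ge\ve_1^2.
\end{equation}
We may also assume that each sequence $(t_k^j-t_k^i,z_k^j-z_k^i)$ either converges or tends to infinity. In the first case we call $i$ and $j$ equivalent.

Suppose that every $V^i$ scatters forward. If $j>i$ is equivalent to $i$, then $V^i$ satisfies \eqref{bubble} at the time $\lim_k(t_k^j-t_k^i)\ge j-i$. Since $\|V^i(t)\|_3\to0$ as $t\to\infty$, every equivalence class is finite. So there is an infinite set $\mathcal J$ of pairwise inequivalent indices.

By \eqref{weak0}, the functions $U(-t_k^j)\phi^j(\cdot-z_k^j)$, $j\in\mathcal J$, become orthogonal as $k\to\infty$. Their inner products with $u_k(0)$ tend to $M(\phi^j)$. Bessel's inequality gives $\sum_{j\in\mathcal J}M(\phi^j)\le A^2$, which contradicts \eqref{masses}.
\end{proof}

Suppose now that some element of $\mathcal G$ does not scatter forward. Applying Lemma \ref{select} to a minimizing sequence, we obtain such an element $u$ of least mass. We claim that $\{u(t):t\ge0\}$ is precompact in $L^2$ modulo translations.

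Let $s_k\to\infty$, and apply Lemma \ref{select} to $u_k=u(\cdot+s_k)$. By minimality $M(V)=M(u)$, so $u(s_k+t_k,\cdot+z_k)\to V(0)$ in $L^2$. If $t_k\to\tau<\infty$ along a subsequence, then Lemma \ref{wc} gives $u(s_k,\cdot+z_k)\to V(-\tau)$ in $L^2$, as claimed.

It remains to exclude $t_k\to\infty$. In that case Lemma \ref{incoming} shows that, along a subsequence, $(U(t_k)u(s_k))(\cdot+z_k)$ has a weak limit $\phi$ of full mass. Hence
\begin{equation}\label{dispersed}
\|u(s_k)-U(-t_k)\phi(\cdot-z_k)\|_2\to0.
\end{equation}
For large $k$, let $\sigma_k$ be the last active time of $u$ in $[0,s_k]$, and let $z_k'$ be a corresponding point in \eqref{bubble}. Then $Z_{[\sigma_k,s_k]}(u)\le C(A)$. By Lemma \ref{incoming}, applied backward in time from $s_k$, every weak limit of
\[
\big(U(\sigma_k-s_k)u(s_k)\big)(\cdot+z_k')
\]
has mass at least $\ve_1^2$. But $\sigma_k-s_k-t_k\to-\infty$, so this sequence tends weakly to zero by \eqref{dispersed} and \eqref{weak0}. This contradiction proves the claim.

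Finally, let $V_*(0)$ be an $L^2$ limit of translates of $u(s_k)$, for some $s_k\to\infty$. By Lemma \ref{wc}, the corresponding solution $V_*$ belongs to $\mathcal G$, and each $V_*(t)$, $t\in\R$, is an $L^2$ limit of translates of $u(s_k+t)$. Hence $V_*$ is a compact solution with $\zeta(V_*(t))\le\zeta_0<1$. This contradicts Lemma \ref{rigid}, and Theorem \ref{TH1} is proved. \qed

\end{document}
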